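\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\BG}{\mathbb G}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\CB}{\mathcal B}
\newcommand{\CF}{\mathcal F}
\newcommand{\CK}{\mathcal K}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\Fa}{\mathfrak a}
\newcommand{\Fg}{\mathfrak g}
\newcommand{\Fh}{\mathfrak h}
\newcommand{\Fn}{\mathfrak n}
\newcommand{\Fo}{\mathfrak o}
\newcommand{\Fu}{\mathfrak u}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\sst}{\mathrm{ss}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
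\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[Wave Front Sets over Function Fields]
{On Wave Front Sets of Automorphic Representations over Function Fields:
Upper Bound in All Characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be a split semisimple group over a global function field. We prove
that the nilpotent orbits supporting Fourier coefficients of an automorphic
representation of $G$ are bounded by the Barbasch--Vogan dual of its Arthur
$\mathrm{SL}_2$. There is no restriction on the type of $G$ or on the
characteristic. To treat bad primes, we extend Lusztig's upper bound for wave
front sets of unipotent principal series characters of finite reductive groups
to all characteristics.
\end{abstract}

\maketitle

\section{Introduction}

The generalized Ramanujan conjecture predicts that a cusp form with a non-zero
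Whittaker coefficient is tempered. Outside the general linear groups, cusp
forms need be neither generic nor tempered, and each of these failures is
measured by nilpotent orbits. The failure of genericity is recorded by the
orbits of the group that support Fourier coefficients. The failure of
temperedness is recorded, following Arthur, by an orbit of the dual group.
This paper compares the two over function fields.

Let $k$ be a global function field of characteristic $p$, with ring of adeles
$\BA$. Let $G$ be a split semisimple group over $k$, with complex dual group
$G^\vee$. Take a nilpotent orbit $\CO^\vee\subset\Fg^\vee$ and an
$\mathfrak{sl}_2$-triple $(e,h,f)$ with $e\in\CO^\vee$. We say that an
irreducible automorphic representation $\pi$ of $G(\BA)$ has {\it Arthur type}
$\CO^\vee$ if, for almost all places $v$, the Satake parameter of $\pi_v$ is
conjugate to
\begin{equation}\label{type}
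c_v=t_v\,q_v^{h/2},
\end{equation}
where $t_v$ lies in a compact subgroup of the centralizer of the triple. The
following theorem was obtained in a recent preprint. At level one it was
conjectured in \cite{GLR26}.

\begin{thm}[\cite{OAI26}]\label{RA}
Every irreducible cuspidal automorphic representation of $G(\BA)$ has an Arthur
type.
\end{thm}

Each nilpotent orbit $\CO$ of the complex Lie algebra $\Fg(\BC)$ gives rise to
a family of Fourier coefficients on $G(\BA)$. Section 2 contains a definition
that is valid for all $p$, and is the usual one when $p$ is very good. Write
$\Fn(\pi)$ for the set of orbits for which one of these coefficients is
non-zero on $\pi$. Write $d$ for the Barbasch--Vogan duality (\cite{BV85}),
from $G^\vee$ to $G$ or from $G$ to $G^\vee$. It reverses the closure order and
satisfies $d(d(\CO))\geq\CO$. The upper bound conjecture of D.~Jiang, stated in
\cite[Conjecture 4.2]{J14} for classical groups over number fields, has the
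following form in our setting.

\begin{conj}\label{conj}
If $\pi$ has Arthur type $\CO^\vee$, then $\CO\leq d(\CO^\vee)$ for every
$\CO\in\Fn(\pi)$.
\end{conj}

For regular $\CO$ this says that generic representations are tempered at almost
all places, which is proved for cusp forms on adjoint simple groups in
\cite{OAI26}. For classical groups over number fields, Jiang and B.~Liu
(\cite{JL21}) proved the bound by passing to one suitably chosen unramified
place. There they apply the theorem of E.~Okada (\cite{Oka21}) on spherical
Arthur representations with real infinitesimal character; see also
\cite{CMO21}. This local theory relies on the local character expansion,
through \cite{MW87} and \cite{BM97}, and on Lusztig's theorem on wave front
sets of finite reductive groups (\cite{L92}, \cite{AA07}). Lusztig's theorem
was extended to good primes by J.~Taylor (\cite{Ta16}), and the problem of bad
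primes is raised by M.~Geck in \cite{Ge21}.

We also work at one unramified place. Over a number field, that place may be
taken to have large residual characteristic. Over a function field all places
have residual characteristic $p$, so we need a local argument that works for
every $p$. We replace nilpotent orbits over the residue field by Hesselink
strata, and show by counting points that they degenerate as they do over $\BC$.
We replace the character expansion by a descent along Moy--Prasad filtrations.
Finally, we prove the required statement on finite groups by specializing it
from characteristic zero with nearby cycles (Theorem \ref{finite}).

\begin{thm}[Main Theorem]\label{main}
Conjecture \ref{conj} holds for every split semisimple group over every global
function field.
\end{thm}

The proof is independent of Theorem \ref{RA}, whose role is to show that the
hypothesis holds for every cusp form. Together they turn any non-zero Fourier
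coefficient into a bound of Ramanujan type.

\begin{cor}\label{bound}
Let $\pi$ be cuspidal, let $\CO\in\Fn(\pi)$, and let $h'$ be the dominant
neutral element of $d(\CO)$. Let $r$ be the irreducible representation of
$G^\vee$ with highest weight $\Lambda$. For almost all $v$, the eigenvalues of
$r(c_v)$ have absolute value at most $q_v^{\langle\Lambda,h'\rangle/2}$.
\end{cor}

Jiang also conjectured that the bound is attained in each Arthur packet. We do
not prove anything about that part of his conjecture.

The paper is organized as follows. Section 2 defines the strata and the Fourier
coefficients. Section 3 recalls what we need about unramified representations
and two-sided cells. In Section 4 we deduce Theorem \ref{main} from a local
statement, Theorem \ref{local}. The three steps of its proof occupy Sections 5,
6 and 7.

\section{Nilpotent orbits and Fourier coefficients}

We regard $G$ as a Chevalley group over $\BZ$, with maximal torus $T$, roots
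$\Phi$, Weyl group $W$, root vectors $e_\alpha$ and root subgroups
$u_\alpha:\BG_a\to G$. Put $\Fa=X_*(T)\otimes\BR$, and identify it with its dual
by a rational $W$-invariant inner product. For $\chi\in\Phi\cup\{0\}$, let
$\Fg^*_\chi$ be the subspace of weight $\chi$ in the coadjoint module. Over
$\BC$ we identify $\Fg^*$ with $\Fg$.

\subsection{Hesselink strata}\label{strata}
Let $H\supset T$ be a split reductive group over $\BZ$, and let $V$ be an
$H$-module that is free of finite rank over $\BZ$. For rational $\beta\in\Fa$,
let $H_\beta\subset P_\beta$ be the Levi and parabolic subgroups of $H$ with
roots $(\alpha,\beta)=0$ and $(\alpha,\beta)\geq0$. Let $V_\beta$ and
$V_{>\beta}$ be the sums of the weight spaces with $(\chi,\beta)=|\beta|^2$ and
$(\chi,\beta)>|\beta|^2$.

Over an algebraically closed field, let $V_\beta^\sst$ be the set of
$Y\in V_\beta$ such that $\beta$ lies in the convex hull of the weights of $gY$
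for every $g\in H_\beta$. Its complement is a finite union of sets
$H_\beta\cdot Z$, where $Z$ is a sum of weight spaces stable under a Borel
subgroup. Since flag varieties are proper, $V_\beta^\sst$ is an open subscheme
of $V_\beta$ over $\BZ$. Put
\[
S_\beta=H\cdot(V_\beta^\sst+V_{>\beta}).
\]

\begin{thm}[\cite{Ke78}, \cite{He79}, \cite{Ki84}; see also \cite{CP13}]
\label{HKN}
Over a perfect field $\kappa$, the set $V(\kappa)\setminus\{0\}$ is the disjoint
union of the sets $S_\beta(\kappa)$. Here $\beta$ runs over a finite set of
dominant vectors which lie in the convex hull of the weights and depend only on
the weights. The map
\[
H(\kappa)\times^{P_\beta(\kappa)}(V_\beta^\sst+V_{>\beta})(\kappa)
\longrightarrow S_\beta(\kappa)
\]
is bijective. The same holds if all weights are translated by a rational vector
fixed by the Weyl group of $H$.
\end{thm}

A vector outside $S_0$ is called {\it unstable}. We apply this theorem to the
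following pairs. For $x\in\Fa$ and $r\in\BR$, let $H_x\subset G$ be the connected
reductive subgroup containing $T$ whose roots are those with $\alpha(x)\in\BZ$.
It acts on
\[
V_{x,r}=\bigoplus_{\chi(x)+r\in\BZ}\Fg^*_\chi .
\]
Over $\BC$, a non-zero unstable vector of $V_{x,r}$ is nilpotent. By the graded
Jacobson--Morozov theorem it has a neutral element in the Lie algebra of $H_x$,
and neutral elements are optimal in the sense of Kempf. Hence a non-empty
stratum $S_\beta(\BC)$ with $\beta\neq0$ lies in a single nilpotent orbit
$\CO(\beta)$ of $\Fg(\BC)$, the one with neutral element $2\beta/|\beta|^2$.

If $S_\beta$ has a point in characteristic $p$, then it has one over $\BC$,
because $V_\beta^\sst$ is open. Thus for a non-zero unstable
$Y\in V_{x,r}(\BF_q)$ we may define
\begin{equation}\label{OY}
\CO(Y)=\CO(\beta),\qquad\text{where } Y\in S_\beta(\BF_q).
\end{equation}

\subsection{Fourier coefficients}\label{FC}
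Let $\CO\neq0$ be a nilpotent orbit of $\Fg(\BC)$, with dominant neutral
cocharacter $\lambda$. Let $U_\CO$ be generated by the root subgroups with
$\alpha(\lambda)\leq-2$, and put
\[
V_\CO=\bigoplus_{\chi(\lambda)=2}\Fg^*_\chi.
\]
By the commutator relations, each $X\in V_\CO$ defines a homomorphism
$X:U_\CO\to\BG_a$ with $X(u_\alpha(z))=zX(e_\alpha)$.

For the pair $(G,\Fg^*)$ and $\beta=2\lambda/|\lambda|^2$ we have
$V_\CO=V_\beta$. We call $X$ {\it non-degenerate} if it lies in $V_\beta^\sst$.
When $p$ is very good, this means that $X$ lies in the geometric nilpotent
orbit with the same weighted Dynkin diagram as $\CO$ (\cite{Pr03}). For
arbitrary $p$, it means that $X$ lies in the nilpotent piece indexed by $\CO$,
and such $X$ exist (\cite{CP13}).

Fix a non-trivial character $\psi$ of $k\backslash\BA$. For a non-degenerate
$X\in V_\CO(k)$ and an automorphic form $\phi$, put
\begin{equation}\label{coef}
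\CF_X(\phi)(g)=\int_{U_\CO(k)\backslash U_\CO(\BA)}
\phi(ug)\,\psi(X(u))^{-1}\,du .
\end{equation}
Automorphic representations are taken to be subrepresentations of the space of
automorphic forms. The set $\Fn(\pi)$ consists of the zero orbit and of those
$\CO$ for which some $\CF_X$ is non-zero on $\pi$.

\section{Unramified representations and two-sided cells}

Let $F=\BF_q((\varpi))$, with ring of integers $\Fo$. Let $\pi$ be an
irreducible unramified representation of $G(F)$ with Satake parameter $c$. The
centralizer of $c$ has a unique open orbit in
$\{N\in\Fg^\vee:\Ad(c)N=qN\}$. We denote by $\CO^\vee(\pi)$ the nilpotent orbit
that contains it. In the rest of this section $G$ is adjoint.

For $w$ in a finite or extended affine Weyl group, let
$C'_w=\sum_{z\leq w}P_{z,w}(q)T_z$ be the Kazhdan--Lusztig element of the Hecke
algebra. We identify representations of a finite Weyl group with those of its
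Hecke algebra. An irreducible representation $E$ belongs to a two-sided cell
$\mathbf c(E)$, normalized so that
\begin{equation}\label{cell}
C'_w\text{ is non-zero on }E\otimes\sgn\text{ for some }w\in\mathbf c(E).
\end{equation}
Let $E^{sp}$ be the special representation of this cell. We normalize the
Springer correspondence so that the trivial representation corresponds to the
regular orbit.

For a split reductive group $H$ and an irreducible representation $E$ of its
Weyl group $W_H$, we use two further pieces of notation. The constituent of the
permutation representation of $H(\BF_q)$ on its flag variety that corresponds to
$E$ is $\rho_E$. The special orbit in $\Fh^*(\BC)$ whose Springer
representation is $(E\otimes\sgn)^{sp}$ is $\CO_E$. For trivial $E$, the
representation $\rho_E$ is trivial and $\CO_E=0$.

\begin{thm}[\cite{KL87}, \cite{L87}, \cite{L89}, \cite{Be09}]\label{cells}
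There is an order-preserving bijection between two-sided cells of the extended
affine Weyl group of $G$ and nilpotent orbits of $\Fg^\vee$. Write
$\CO^\vee_w$ for the orbit attached to the cell of $w$.
\begin{enumerate}
\item Let $M$ be a simple module of the Iwahori--Hecke algebra, and let $N$ be
the nilpotent part of its Kazhdan--Lusztig parameter. If $C'_wM\neq0$, then
$N\in\overline{\CO^\vee_w}$.
\item Let $y$ lie in the closed fundamental alcove, and regard $W_y=W_{H_y}$ as
a finite parabolic subgroup of the affine Weyl group. If $E$ is an irreducible
representation of $W_y$ and $w\in\mathbf c(E)$, then the truncated induction
$j_{W_y}^W(E^{sp})$ is the Springer representation of $\CO^\vee_w$.
\end{enumerate}
\end{thm}

In (2), the orbit $\CO^\vee_w$ is the Sommers dual of the pair $(H_y,\CO_E)$.
By \cite{So01} and \cite{Ac03}, the Barbasch--Vogan dual of a Sommers dual
dominates the orbit one started with:
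\begin{equation}\label{sommers}
G(\BC)\cdot\CO_E\leq d(\CO^\vee_w).
\end{equation}

Let $G_{x,r}\supset G_{x,r+}$, for $x\in\Fa$ and $r\geq0$, be the Moy--Prasad
subgroups of $G(F)$ (\cite{MP94}). Then $G_{x,0}/G_{x,0+}=H_x(\BF_q)$. For real
infinitesimal characters, the next statement is part of the argument in
\cite{Oka21} and \cite{CMO21}.

\begin{prop}\label{parahoric}
Let $y\in\Fa$. Every irreducible constituent of the $H_y(\BF_q)$-module
$\pi^{G_{y,0+}}$ is of the form $\rho_E$ with
$G(\BC)\cdot\CO_E\leq d(\CO^\vee(\pi))$.
\end{prop}

\begin{proof}
After conjugation, $y$ lies in the closed fundamental alcove. The representation
$\pi$ embeds in an unramified principal series. The $G_{y,0+}$-invariants of the
latter are a sum of copies of the permutation representation on the flag
variety of $H_y$. Hence each constituent is some $\rho_E$, and $E$ occurs in the
module of Iwahori invariants of $\pi$.

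Let $M$ be the twist of this module by the Iwahori--Matsumoto involution. It
contains the sign representation of the Hecke algebra of $W$, so the nilpotent
part of its parameter lies in the open orbit (\cite{BM94}, \cite{Re94}). It
therefore belongs to $\CO^\vee(\pi)$. Since $E\otimes\sgn$ occurs in $M$,
\eqref{cell} gives $w\in\mathbf c(E)$ with $C'_wM\neq0$. Theorem \ref{cells}
gives $\CO^\vee(\pi)\leq\CO^\vee_w$. Now apply $d$ and use \eqref{sommers}.
\end{proof}

\section{Arthur types and unramified local components}

The global results follow from a local theorem, which is proved in the next
three sections.

\begin{thm}\label{local}
Let $\psi$ be a character of $F$ that is trivial on $\Fo$ and non-trivial on
$\varpi^{-1}\Fo$. Let $X\in V_\CO(\Fo)$ have non-degenerate reduction. If $\pi$
is an irreducible unramified representation of $G(F)$ with
$\Hom_{U_\CO(F)}(\pi,\psi\circ X)\neq0$, then $\CO\leq d(\CO^\vee(\pi))$.
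\end{thm}

\subsection{Proof of Theorem \ref{main}}
Suppose that $\CF_X$ is non-zero on $\pi$, where $X\in V_\CO(k)$ is
non-degenerate. Non-degeneracy is an open condition. So we can choose a place
$v$ at which \eqref{type} holds and at which $\psi_v$ and $X$ satisfy the
hypotheses of Theorem \ref{local}.

The functional $\phi\mapsto\CF_X(\phi)(1)$ is non-zero on some pure tensor.
Fixing its components away from $v$ gives a non-zero element of
$\Hom_{U_\CO(k_v)}(\pi_v,\psi_v\circ X)$. Since $\Ad(c_v)e=q_ve$, we have
$\CO^\vee\leq\CO^\vee(\pi_v)$. Therefore
\[
\CO\leq d(\CO^\vee(\pi_v))\leq d(\CO^\vee).
\]
This proves Theorem \ref{main}.

\subsection{Proof of Corollary \ref{bound}}
By Theorems \ref{RA} and \ref{main}, the Arthur type of $\pi$ satisfies
$\CO^\vee\leq d(d(\CO^\vee))\leq d(\CO)$. The largest eigenvalue of $h$ in $r$ is
one less than the size of the largest Jordan block of $e$ in $r$. This size does
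not increase under degeneration, so that eigenvalue is at most
$\langle\Lambda,h'\rangle$. The corollary now follows from \eqref{type}.

\section{Proof of Theorem \ref{local}, degeneration of strata}

Let $(H,V)=(H_x,V_{x,r})$, and take $\mu\in\Fa$ and $c\in\BR$. Let $H'$ be the
centralizer of $\mu$ in $H$. Let $V'$ and $V''$ be the sums of the weight spaces
of $V$ with $\chi(\mu)=c$ and $\chi(\mu)>c$. For small $\epsilon>0$,
\[
(H',V')=(H_{x+\epsilon\mu},\,V_{x+\epsilon\mu,\,r-\epsilon c}),
\]
so \eqref{OY} applies to both pairs.

\begin{lem}\label{degeneration}
Let $Y=Y'+Y''$ with $0\neq Y'\in V'(\BF_q)$ and $Y''\in V''(\BF_q)$. Assume that
$Y$ is unstable for $H$ and that $Y'$ is unstable for $H'$. Then
$\CO(Y')\leq\CO(Y)$.
\end{lem}

\begin{proof}
We use the recursion by which points of strata are counted in \cite{Ki84} and
\cite{CP13}. For any pair $(H,V)$ as in Theorem \ref{HKN}, call a subspace
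$Z\subset V$ {\it standard} if it is a sum of weight spaces and is stable, over
$\BZ$, under a Borel subgroup containing $T$. Let $\Av_H$ denote averaging over
$H(\BF_q)$. We claim that there is an identity of functions on $V(\BF_q)$,
\begin{equation}\label{universal}
1_{S_\beta}=\sum_{Z\ \mathrm{standard}}n_{\beta,Z}(q)\,\Av_H(1_Z),
\end{equation}
with polynomials $n_{\beta,Z}$ that are the same for all prime powers $q$.

We allow translated weights, and argue by induction on the dimension of the
linear span of the weights. Let $\beta\neq0$. The set $V_\beta^\sst$ is the
stratum $S_0$ of $(H_\beta,V_\beta)$ after the weights are translated by
$-\beta$. The new weights lie in the old span and are orthogonal to $\beta$, so
the induction hypothesis applies to them. If $Z\subset V_\beta$ is standard for
$H_\beta$, then $Z+V_{>\beta}$ is standard for $H$. Hence \eqref{universal}
follows from the identity
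\[
1_{S_\beta}=\#(H/P_\beta)(\BF_q)\cdot
\Av_H\bigl(1_{V_\beta^\sst+V_{>\beta}}\bigr),
\]
which holds by Theorem \ref{HKN}. For $\beta=0$, use
$1_{S_0}=1_V-1_{\{0\}}-\sum_{\beta\neq0}1_{S_\beta}$. This also starts the
induction, and the claim is proved.

Let $S_\beta\subset V$ and $S'_\gamma\subset V'$ be the strata containing $Y$
and $Y'$. Put
\[
N(q)=\#\bigl(S_\beta\cap(S'_\gamma+V'')\bigr)(\BF_q).
\]
If $Z'\subset V'$ is standard for $H'$, then $Z'+V''$ is standard for $H$. Apply
\eqref{universal} to both strata. Then $N(q)$ is a fixed polynomial combination
of the sums $\sum_{z\in Z_1(\BF_q)}\Av_H(1_{Z_2})(z)$, with $Z_1$ and $Z_2$
standard. After translating $Z_2$ by an element of $W_H$, both subspaces are
stable under the same Borel subgroup. By the Bruhat decomposition, the sum is
then equal to
\[
\frac{\sum_{w\in W_H}q^{\ell(w)+\dim(Z_1\cap wZ_2)}}
{\sum_{w\in W_H}q^{\ell(w)}}.
\]
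Thus $N(q)$ is given by one rational function for all prime powers $q$.

This function is not zero, because $Y$ is counted. So the constructible set
$S_\beta\cap(S'_\gamma+V'')$ has points in infinitely many characteristics, and
hence has a complex point $\widetilde Y=\widetilde Y'+\widetilde Y''$. The
element $\widetilde Y$ is nilpotent, and $\widetilde Y'$ is a limit of scalar
multiples of its $T(\BC)$-conjugates. Therefore $\CO(\gamma)\leq\CO(\beta)$.
\end{proof}

\section{Proof of Theorem \ref{local}, finite reductive groups}

In this section $H$ is any split reductive group over $\BZ$, with maximal torus
$T$, Borel subgroup $B\supset T$ and flag variety $\CB=H/B$. Fix a rational
cocharacter $\mu$ and a rational number $c>0$. Let $P$ be the parabolic
subgroup with roots $\alpha(\mu)\leq0$, and let $U$ be its normal subgroup with
roots $\alpha(\mu)\leq-c$. Put
\[
V=\bigoplus_{\chi(\mu)=c}\Fh^*_\chi .
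\]
As in Section \ref{FC}, each $Y\in V$ is a homomorphism $U\to\BG_a$. The group
$P$ acts on these homomorphisms through its Levi quotient.

Let $\psi_0$ be a non-trivial character of $\BF_q$. Let $R$ be the ring of Witt
vectors of $\BF_q$, with fraction field $K$. Fix a prime $\ell\neq p$, an
embedding $K\subset\BC$, and an isomorphism $\Ql\cong\BC$.

\begin{thm}\label{finite}
Let $q$ be any prime power, and let $0\neq Y\in V(\BF_q)$. If the character
$\psi_0\circ Y$ of $U(\BF_q)$ occurs in $\rho_E$, then $Y$ has a lift
$\widetilde Y\in V(R)$ that lies in $\overline{\CO_E}$.
\end{thm}

We first prove a vanishing statement over $\BC$. For $w\in W_H$, let $\CK_w$ be
the intersection complex of $\overline{BwB/B}$. Let $I_w$ be the annihilator, in
the enveloping algebra of $\Fh$, of the global sections of the corresponding
$\mathcal D$-module. By \cite{BV82} and \cite{Jo85}, the associated variety of
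$I_w$ is $\overline{\CO_E}$ when $w\in\mathbf c(E\otimes\sgn)$.

\begin{lem}\label{complex}
Let $w\in\mathbf c(E\otimes\sgn)$ and $Y\in V(\BC)\setminus\overline{\CO_E}$.
Let $\CK$ be a translate of $\CK_w$ under $H(\BC)$, and let $a_b:U\to\CB$ be the
orbit map of a point $b$. Then the complex $Y_!\,a_b^*\CK$ on the affine line
has constant cohomology sheaves.
\end{lem}

\begin{proof}
Let $\CM$ be the $\mathcal D$-module of $\CK$. For $z\in\BC^\times$, let $\CN$ be
the direct image of $e^{zY}\boxtimes\CM$ under the action map
$U\times\CB\to\CB$. Its derived global sections are computed by a twisted de
Rham complex $\Omega^\bullet(U)\otimes\Gamma(\CB,\CM)$, on which $\xi\in\Fh$ acts
at the point $u$ through $\Ad(u^{-1})\xi$. The ideal $I_w$ is stable under
conjugation, so it annihilates this complex. By the Beilinson--Bernstein
theorem, $\Gamma$ is exact and faithful. Hence $I_w$ annihilates the global
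sections of every cohomology module of $\CN$.

These modules are equivariant under the unipotent group $U$ against a non-zero
multiple $Y_1$ of $Y$. If one of them is non-zero, it has a section $m\neq0$ on
which $\Fu$ acts by $Y_1$. By Matumoto's theorem (\cite{Ma87}), $Y_1$ then lies
in the associated variety of $I_w$. We recall the reason. Filter the enveloping
algebra by giving degree $c+\alpha(\mu)$ to vectors of weight $\alpha$. The
associated graded of the module generated by $m$ is a non-zero graded quotient
of $\BC[Y_1+\Fu^\perp]$. The linear coordinates centered at $Y_1$ have positive
degree, so the support of this quotient contains $Y_1$. The quotient is also
annihilated by $\mathrm{gr}\,I_w$.

Since $Y_1\notin\overline{\CO_E}$, we conclude that $\CN=0$ for all $z\neq0$.
Take fibres at $b$. By base change, the Fourier transform of the holonomic
complex $Y_*a_b^!\CM$ has zero fibre at each non-zero point, so it is supported
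at the origin. Thus the cohomology modules of $Y_*a_b^!\CM$ are trivial
connections. Verdier duality and the Riemann--Hilbert correspondence give the
lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Assume that no lift of $Y$ lies in $\overline{\CO_E}$. Let $M_Y$ be the space of
functions $f$ on $\CB(\BF_q)$ with $f(ub)=\psi_0(Y(u))f(b)$ for all
$u\in U(\BF_q)$. It is a module for the Hecke algebra of $W_H$. It contains $E$,
because $\rho_E$ is self-dual and contains $\psi_0\circ Y$. We will show that
$C'_w$ annihilates $M_Y$ for every $w\in\mathbf c(E\otimes\sgn)$. This
contradicts \eqref{cell}.

{\bf Step (1): specialization.}
Let $K_0(\CB_K)$ be the Grothendieck group of constructible $\Ql$-sheaves on
$\CB_K$. The generic Hecke algebra acts on it by convolution, with its parameter
acting by the Tate twist $(-1)$. The element $C'_w$ acts as convolution with a
shift of $\CK_w$ (\cite{KL80}).

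Fix a lift of the geometric Frobenius to the Galois group of $K$. Its traces on
the stalks of nearby cycles define an additive map
\[
\mathrm{sp}:K_0(\CB_K)\longrightarrow\{\text{functions on }\CB(\BF_q)\}.
\]
For a simple reflection $s$, the operator $T_s+1$ is push-forward followed by
pull-back along a $\mathbb P^1$-bundle defined over $R$. Nearby cycles commute
with proper push-forward and with smooth pull-back. Hence $\mathrm{sp}$ commutes
with the whole Hecke algebra.

{\bf Step (2): lifting an orbit.}
The space $M_Y$ is spanned by the functions $\delta_b$, where $b\in\CB(\BF_q)$ is
a point on whose stabilizer $\psi_0\circ Y$ is trivial. Here $\delta_b$ is
supported on $U(\BF_q)b$, and $\delta_b(b)=1$.

Write $b=gzB$ with $g\in P(\BF_q)$ and $z\in W_H$. The coordinates of $g^{-1}Y$
vanish on the root subgroups of $U\cap zBz^{-1}$. Lift $g^{-1}Y$ to $V(R)$
keeping these coordinates zero, and lift $g$ to $P(R)$. We obtain lifts
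$\tilde b$ of $b$ and $\widetilde Y$ of $Y$ such that $\widetilde Y$ is trivial
on the stabilizer of $\tilde b$ in $U$.

The orbit $A=U\tilde b$ is smooth over $R$. It is closed in the orbit
$\Omega=PzB/B$, since it is a fibre of
$\Omega\to P/U(P\cap zBz^{-1})$. The homomorphism $\widetilde Y$ descends to a
smooth map $\varphi:A\to\mathbb A^1_R$. Put $A_0=\varphi^{-1}(0)$.

{\bf Step (3): a class annihilated by $C'_w$.}
There is no Artin--Schreier sheaf over $K$, so we use the substitute provided by
Gaitsgory's Kirillov model. Let $\iota:\BG_m\to\mathbb A^1$ be the inclusion, and
let $\mathcal G$ be the extension by zero of $\varphi^*R\iota_*\Ql$ from $A_K$ to
$\CB_K$. Up to shift, each geometric stalk of the convolution of $\mathcal G$
with $\CK_w$ is
\[
R\Gamma_c\bigl(\mathbb A^1,\,R\iota_*\Ql\otimes\varphi_!(\CK|_A)\bigr)
\]
for a translate $\CK$ of $\CK_w$ or of $\CK_{w^{-1}}$, according to the convention
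for convolution. Both elements lie in the same two-sided cell.

The map $U\to A$ is a bundle of affine spaces, and
$\widetilde Y\notin\overline{\CO_E}$. So $\varphi_!(\CK|_A)$ has constant
cohomology sheaves by Lemma \ref{complex}. Since
$R\Gamma_c(\mathbb A^1,R\iota_*\Ql)=0$, every stalk vanishes. By Step (1), $C'_w$
annihilates the function $f=\mathrm{sp}[\mathcal G]$.

{\bf Step (4): induction on $P$-orbits.}
The class of $\mathcal G$ is $[(\Ql)_A]-[(\Ql)_{A_0}(-1)]$. Both $A$ and $A_0$
are smooth over $R$ and closed in $\Omega$. Hence $f$ is supported on the
Schubert variety $\overline\Omega(\BF_q)$, and on $\Omega(\BF_q)$ it equals
\[
1_A-q\,1_{A_0}=-\sum_{t\in\BF_q^\times}\psi_0(t\varphi)\,1_A .
\]
Project $f$ to $M_Y$ by averaging over $U(\BF_q)$. The projection commutes with
the Hecke algebra, and only the term $t=1$ survives it. Thus $C'_w$ annihilates
$-\delta_b+f'$, where $f'\in M_Y$ is supported on $P$-orbits of smaller
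dimension than $\Omega$. By induction on $\dim\Omega$, it annihilates $f'$, and
therefore also $\delta_b$. This completes the proof.
\end{proof}

\section{Proof of Theorem \ref{local}, descent to depth zero}

The argument of this section follows the descent of Moy--Prasad types in
\cite{MP94} and \cite{D02}, with Hesselink strata in place of
$\mathfrak{sl}_2$-triples.

We may assume that $G$ is adjoint. Indeed, lift the Satake parameter to the
simply connected cover of $G^\vee$. Then $\pi$ is a subquotient of the pull-back
of the corresponding unramified representation of the adjoint group. The
central isogeny identifies the groups $U_\CO$, twisted Jacquet functors are
exact, and $\CO^\vee(\pi)$ does not change.

Put $\psi_0(z)=\psi(\varpi^{-1}z)$ for $z\in\BF_q$. For $r>0$, the characters of
$G_{x,r}/G_{x,r+}$ are indexed by $Y\in V_{x,r}(\BF_q)$, compatibly with the
action of $H_x(\BF_q)$. The character $\theta_Y$ indexed by $Y$ satisfies
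\[
\theta_Y(u_\alpha(\varpi^nz))=\psi_0(zY(e_\alpha))
\qquad(\alpha(x)+n=r,\ z\in\BF_q).
\]
We say that $Y$ {\it occurs at} $(x,r)$ if $\theta_Y$ occurs in $\pi$.

\begin{lem}\label{unstable}
If $Y$ occurs at $(x,r)$, then $Y$ is unstable for $H_x$.
\end{lem}

\begin{proof}
The space of $\pi$ is spanned by vectors fixed by Iwahori subgroups. Hence
$\theta_Y$ is trivial on the intersection of $G_{x,r}$ with some Iwahori
subgroup. By the affine Bruhat decomposition, after conjugating by $G_{x,0}$ we
may assume that this subgroup is $G_{y,0}$ with $y\in\Fa$.

If $Y$ has a non-zero component of weight $-\alpha$, and $\alpha(x)+n=r$, then
$\alpha(y)+n\leq0$. This applies to $\alpha=0$ as well. So all weights of $Y$ are
positive on $y-x$, and $Y$ is unstable.
\end{proof}

Let $\Sigma\subset\Fa\times\BR_{>0}$ be the set of points at which some $Y\neq0$
with $\CO(Y)\geq\CO$ occurs. Consider the hyperplanes
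\[
\alpha(x)+n=0\quad(\alpha\in\Phi),\qquad
\alpha(x)+n=r\quad(\alpha\in\Phi\cup\{0\}),
\]
with $n\in\BZ$. They form a locally finite rational arrangement in
$\Fa\times\BR$. All the groups involved are constant on its facets, so $\Sigma$
is a union of facets. Conjugation by $T(F)$ shows that $\Sigma$ is stable under
translation by $X_*(T)$.

\begin{lem}\label{sigma}
\begin{enumerate}
\item The set $\Sigma$ is non-empty.
\item The set $\Sigma$ is closed in $\Fa\times\BR_{>0}$.
\item Let $(x,r)\in\Sigma$ and $V=V_{x,r}$. There is a rational $\beta\neq0$ with
$\CO(\beta)\geq\CO$ such that, for all small $\epsilon>0$, an element of
$V_\beta^\sst(\BF_q)$ occurs at $(x+\epsilon\beta,\,r-\epsilon|\beta|^2)$. In
particular, this point lies in $\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $l$ be a non-zero functional as in Theorem \ref{local}, and choose
$v\in\pi$ with $l(v)\neq0$. Let $r$ be large and irrational, and put
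$x=-\frac{r+1}{2}\lambda$. Then $H_x$ is the centralizer of $\lambda$, and
$V_{x,r}=V_\CO$. The reduction $Y$ of $X$ satisfies $\CO(Y)=\CO$.

The group $G_{x,r}$ contains $u_\alpha(\varpi^n\Fo)$ exactly when
\[
n\geq r+\tfrac{r+1}{2}\,\alpha(\lambda).
\]
For $\alpha(\lambda)=-2$ this means $n\geq-1$. So $\theta_Y$ agrees with
$\psi\circ X$ on $G_{x,r}\cap U_\CO(F)$. For $\alpha(\lambda)\geq-1$ it forces
$n\geq(r-1)/2$. So for large $r$ these root subgroups of $G_{x,r}$, and its torus
part, fix $v$. The character $\theta_Y$ is trivial on them.

The group $G_{x,r}$ is the product of its root subgroups and its torus part, in
any order. It follows that $l(\pi(g)v)=\theta_Y(g)l(v)$ for all $g\in G_{x,r}$.
Hence the projection of $v$ to the $\theta_Y$-isotypic subspace is non-zero.

For the other two parts, fix $(x,r)$ and let
$(x',r')=(x+\epsilon\mu,\,r-\epsilon c)$ with $\epsilon>0$ small. Then
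\[
G_{x,r+}\subset G_{x',r'+}\subset G_{x',r'}\subset G_{x,r}.
\]
In the notation of Section 5, $\theta_Y$ restricts to $\theta_{Y'}$ on
$G_{x',r'}$ if and only if $Y\in Y'+V''(\BF_q)$.

(2) Suppose that $(x,r)$ lies in the closure of a facet of $\Sigma$. Take
$(x',r')$ in this facet, and let $Y'\neq0$ occur there with $\CO(Y')\geq\CO$. A
$\theta_{Y'}$-eigenvector is fixed by $G_{x,r+}$. Decomposing it under the
abelian group $G_{x,r}/G_{x,r+}$ shows that some $Y\in Y'+V''(\BF_q)$ occurs at
$(x,r)$. By Lemmas \ref{unstable} and \ref{degeneration}, we have
$\CO(Y)\geq\CO(Y')\geq\CO$.

(3) Let $Y$ occur at $(x,r)$ with $\CO(Y)\geq\CO$. By Theorem \ref{HKN} we may
conjugate it into $V_\beta^\sst+V_{>\beta}$, and $\beta\neq0$ by Lemma
\ref{unstable}. Take $\mu=\beta$ and $c=|\beta|^2$. The component
$Y'\in V_\beta^\sst$ then occurs at $(x',r')$. It lies in the stratum with label
$\beta$ of the pair $(H_\beta,V_\beta)$, so $\CO(Y')=\CO(\beta)=\CO(Y)$.
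\end{proof}

We now finish the proof of Theorem \ref{local}. By Lemma \ref{sigma}(3), the
function $r$ has no minimum on $\Sigma$. The quotient $\Fa/X_*(T)$ is compact, so
parts (1) and (2) show that the infimum of $r$ is $0$. By local finiteness, some
facet of $\Sigma$ has a rational point $(y,0)$ in its closure.

Apply Lemma \ref{sigma}(3) at a rational point of this facet very close to
$(y,0)$. We obtain a rational point $(x,r)=(y-\mu,c)$, still very close to
$(y,0)$, and a vector $\beta$ with $\CO(\beta)\geq\CO$. At this point
$V_{x,r}=V_\beta$, and some $Y\in V_\beta^\sst(\BF_q)$ occurs.

Since $(x,r)$ is close to $(y,0)$ and $r>0$, we have
\[
G_{y,0+}\subset G_{x,r+}\subset G_{x,r}\subset G_{y,0}.
\]
Take $H=H_y$ in Section 6, with these $\mu$ and $c$. Then
$G_{x,r}/G_{y,0+}=U(\BF_q)$ and $V_{x,r}=V$, and $\theta_Y$ is the character
$\psi_0\circ Y$. This character therefore occurs in a constituent of
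$\pi^{G_{y,0+}}$. By Proposition \ref{parahoric}, that constituent is some
$\rho_E$.

Theorem \ref{finite} provides a lift $\widetilde Y\in V(R)$ of $Y$ that lies in
$\overline{\CO_E}$. Since $V_\beta^\sst$ is open over $\BZ$, the element
$\widetilde Y$ lies in $V_\beta^\sst(\BC)\subset\CO(\beta)$. Combining this with
Proposition \ref{parahoric}, we obtain
\[
\CO\leq\CO(\beta)\leq G(\BC)\cdot\CO_E\leq d(\CO^\vee(\pi)).
\]
This completes the proof of Theorem \ref{local}, and hence of Theorem
\ref{main}.

\end{document}
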